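\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\Z{\mathbb Z} \def\cS{\mathcal S} \def\cL{\mathcal L}

\title{Minimal words in braid groups with a fixed number of strands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for each large enough $n$, deciding whether a word in the Artin generators of the braid group $B_n$ has minimal length is co-NP-complete.
Paterson and Razborov proved this in 1991 with $n$ as a part of the input, which left open the case of a fixed braid group.
Our main tool is the set-retraction onto a parabolic subgroup, applied directly to words.
We use it both to encode a computation in a braid and to bound lengths from below.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

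For $n\ge2$ the \emph{braid group} on $n$ strands is the Artin group
\[
B_n=\langle \sigma_1,\dots,\sigma_{n-1}\mid \sigma_i\sigma_{i+1}\sigma_i=\sigma_{i+1}\sigma_i\sigma_{i+1},\ \sigma_i\sigma_j=\sigma_j\sigma_i\text{ for }|i-j|\ge2\rangle\,.
\]
A word over $\sigma_1^{\pm1},\dots,\sigma_{n-1}^{\pm1}$ is called \emph{minimal} if no shorter word represents the same braid.
A word is the same thing as a braid diagram, and the minimal words are the diagrams with the least possible number of crossings.

A classical question on braid groups is whether minimal words can be recognized, or found, in polynomial time.
Paterson--Razborov \cite{PatRaz1} proved that the set of minimal words is co-NP-complete when the number of strands is unbounded.
Their reduction uses more and more strands, so it says nothing about a given group $B_n$.
As far as we know, the question has remained open for every $n\ge4$ (see Berger \cite{Berge1} for the problem and Fromentin \cite{Frome1} for experiments in $B_4$).
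In this paper we answer it for all large enough $n$.

\begin{thm}\label{thm1_1}
There exists $n_0$ such that the following hold for every $n\ge n_0$.
\begin{itemize}
\item[(1)]
The set of minimal words of $B_n$ is co-NP-complete.
In particular, computing the length of an element of $B_n$ is NP-hard.
\item[(2)]
No algorithm decides, given three words $\alpha,\beta,\gamma$, whether $\alpha\beta^k\gamma$ is minimal in $B_n$ for all $k\ge0$.
In particular, the set of minimal words of $B_n$ is neither regular nor context-free.
\end{itemize}
\end{thm}

The known results for fixed Artin groups point the other way.
Minimal words can be found in polynomial time in $B_3$ by Berger \cite{Berge1}, and in Artin groups without subdiagrams of type $A_3$ or $B_3$ by Blasco-Garc\'ia--Cumplido--Holt--Morris-Wright--Rees \cite{BCHMR1}.
They form a regular language in $B_3$ by Sabalka \cite{Sabal1}, and in Artin groups of large type by Holt--Rees \cite{HolRee1}.
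A polynomial algorithm for each $B_n$ is sometimes attributed to an unpublished preprint of Tatsuoka, which we have not seen.
By Theorem \ref{thm1_1} such an algorithm would imply ${\rm P}={\rm NP}$.
Our $n_0$ is very large, and we prove nothing about small groups such as $B_4$.

Let $A_X$ be a standard parabolic subgroup of an Artin group $A$.
Building on Charney--Paris \cite{ChaPar1}, Blufstein--Paris \cite[Proposition 2.3]{BluPar1} define a set-retraction $A\to A_X$ on words: each letter is erased or replaced by one letter, according to the image of the preceding letters in the Coxeter group.
For braid groups this is the familiar erasing of strands, and our proof comes from applying many such retractions to the same word.
Their average allows us to give weights to the strands.
The different retractions of one braid on ten strands encode the choices of a computation.
Finally, retractions bound from below the number of crossings of each kind, and force any shorter diagram to carry out that computation.
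Since the retraction never lengthens a word, the hardness in Theorem \ref{thm1_1} passes to every Artin group having $B_{n_0}$ as a standard parabolic subgroup.

The use of cables as heavy strands comes from Paterson--Razborov \cite{PatRaz1}.
The hard problem from which we start is built on the construction of Mihailova \cite{Mihai1}, and it is essentially the bounded membership problem of Myasnikov--Nikolaev--Ushakov \cite{MyNiUs1}.

\section{Proofs}\label{sec2}

We identify words with diagrams.
At a positive crossing the strand which moves to the right passes in front.
We denote by $|D|$ the length of a diagram $D$, and by $c_{xy}(D)$ the number of crossings between two strands $x$ and $y$.
For a set $X$ of strands, $\pi_X(D)$ is the diagram obtained by erasing the other strands.
The braid represented by $\pi_X(D)$ depends only on the braid represented by $D$, and $\pi_X$ is a homomorphism on pure braids.
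When $X$ consists of consecutive strands, this is the retraction of \cite{BluPar1}.
Taking $X=\{x,y\}$, we see that the signed number of crossings between $x$ and $y$ is an invariant.
So, if these crossings are all positive in $D$, then no equivalent diagram has fewer of them.

We refer to \cite[Chapter 9]{ECHLPT1} for the following facts.
The word problem in $B_n$ is solvable in quadratic time.
The monoid of positive braids embeds in $B_n$ and is a lattice for the prefix order $\preceq$.
The prefixes of the half twist $\Delta$, called \emph{simple} braids, are the positive braids in which any two strands cross at most once.
Conjugation by $\Delta$ is the \emph{flip} $\sigma_i\mapsto\sigma_{n-i}$, and $\Delta^2$ is central.

Suppose that each strand $x$ has a positive integer \emph{weight} $\mu_x$.
We set $|D|_\mu=\sum_{\{x,y\}}\mu_x\mu_y\,c_{xy}(D)$.
Replacing each strand $x$ by $\mu_x$ parallel strands gives a diagram $D^\mu$ of length $|D|_\mu$, whose braid depends only on the braid of $D$.

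\begin{lem}\label{lem2_1}
The least length of a diagram equivalent to $D^\mu$ is the minimum of $|D'|_\mu$ over the diagrams $D'$ equivalent to $D$.
\end{lem}

\begin{proof}
One inequality is clear.
Let $\hat D$ be equivalent to $D^\mu$.
Form a set $X$ by choosing one strand in each cable, uniformly and independently.
Then $\pi_X(\hat D)$ is equivalent to $D$, and the expected value of $|\pi_X(\hat D)|_\mu$ is the number of crossings of $\hat D$ between different cables.
Hence $|\pi_X(\hat D)|_\mu\le|\hat D|$ for some $X$.
\end{proof}

The first ingredient of our lower bounds concerns three strands.
It will force two strands to meet regularly.

\begin{lem}\label{lem2_2}
Let $D_0$ and $D$ be equivalent diagrams on three strands $v,p,x$, and let $\rho,\lambda\ge1$.
Assume that, in $D_0$, the strands $p$ and $x$ do not cross, the crossings of $v$ with $p$ are positive, and among any $\rho+1$ consecutive ones there are two successive ones between which the signed number of crossings of $v$ with $x$ is nonzero.
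Assume that $D$ has $s$ disjoint subwords, each made of at least $\rho+\lambda$ crossings of $v$ with $p$.
Then
\[
\lambda s\le c_{px}(D)+c_{vp}(D)-c_{vp}(D_0)\,.
\]
\end{lem}

\begin{proof}
A diagram in which $p$ and $x$ do not cross describes a path of $v$ in a twice punctured plane.
We view it as an edge path in a graph with three vertices and four edges, and the braid determines the corresponding reduced path.
The reduced path of $D_0$ crosses $p$ exactly $c_{vp}(D_0)$ times, and at most $\rho$ times in a row.

We rewrite each crossing of $p$ with $x$ in $D$ by means of the identity $\sigma_i^{\varepsilon}=\Delta^{\varepsilon}\sigma_i^{-\varepsilon}\sigma_{3-i}^{-\varepsilon}$, where $\varepsilon=\pm1$.
In the last two letters $v$ crosses each of $p$ and $x$ once.
We then move all the half twists to the end.
This changes neither the strands nor the sign of any crossing, and the half twists cancel because the signed number of crossings of $p$ with $x$ is zero.
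We obtain an edge path which crosses $p$ exactly $c_{px}(D)+c_{vp}(D)$ times and which reduces to the reduced path of $D_0$.
In each of the $s$ subwords at most $\rho$ edges survive the reduction, so at least $\lambda$ are cancelled.
\end{proof}

The second ingredient is a rigid braid.
We consider $m\ge3$ strands called \emph{poles} and one more strand called the \emph{needle}.
A \emph{thread} is a positive diagram in which every crossing involves the needle.
Given the starting position, we write it as the list of the poles that the needle crosses.
No defining relation applies to a thread, so it is the only positive word which represents its braid.
A thread $u$ is \emph{full} if it is a pure braid and, for any two adjacent poles $P,Q$, it contains $(P^2Q^2)^2$ or $(Q^2P^2)^2$.
For $t=a|u|+b$ with $0\le b<|u|$, we denote by $\ell(t)$ the product of $u^a$ and the first $b$ letters of $u$.
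We set $\cL=\{\ell(t)\Delta^b\mid t,b\in\Z\}$.

\begin{lem}\label{lem2_3}
Let $u$ be a full thread.
If $k\ge1$ and $g^{-1}u^kg$ is positive, then $g\in\cL$.
Moreover, $u$ is pseudo-Anosov.
\end{lem}

\begin{proof}
We may assume that $g$ is positive.
If $x$ and $g^{-1}xg$ are positive, then $s=g\wedge\Delta$ satisfies $s\preceq xg\wedge x\Delta=xs$, so $s^{-1}xs$ is positive.
Hence, by induction and up to a flip, it suffices to show the following.
If $x=\ell(t)^{-1}u^k\ell(t)$, $s$ is simple and $x'=s^{-1}xs$ is positive, then $\ell(t)s\in\cL$.

We name the strands of $x'$ by following them through $s$.
The poles are unlinked in $x'$, so $x'$ is a thread.
For a prefix $p$ of $x^2$ we write $p\vee s=p\,s_p=s\,p'$.
Then $s_p$ is simple since $p\vee s\preceq p\Delta$, and $p'$ is a prefix of $x'^2$ which increases with $p$.
So, to each subword $z$ of $x^2$ corresponds a subword $z'$ of $x'^2$, compatibly with concatenation, such that $zs_2=s_1z'$ with $s_1,s_2$ simple.
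Each pole is crossed in $z'$ as many times as in $z$, up to $1$.
Take $z=z_1z_2$ with $z_1=z_2=P^2Q^2$.
Both $z_1'$ and $z_2'$ cross $P$ and $Q$, while $z'$ crosses any other pole at most once.
Hence no pole lies between $P$ and $Q$ in $x'$.

It follows that $s$ preserves or reverses the order of the poles.
In the first case $s$ is a thread, and the equalities $x^is=sx'^i$ show that $s$ is a prefix of a power of $x$.
In the second case $s^*=s^{-1}\Delta$ is a thread, and $x'^is^*=s^*(\Delta^{-1}x\Delta)^i$ shows that $s=q^{-1}\Delta$ for a suffix $q$ of a power of $x$.
In both cases $\ell(t)s\in\cL$.

Thus $\langle u,\Delta^2\rangle$ has finite index in the centralizer of any nontrivial power of $u$.
In particular $u$ is not periodic.
If $u$ were reducible, then a nontrivial power of the Dehn twist along a reducing curve would be equal to $u^a\Delta^{2b}$ with $a\ne0$.
This is impossible since the centralizer of a Dehn twist in $B_{m+1}$ contains $\Z^3$.
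\end{proof}

\begin{prop}\label{prop2_4}
Let $u$ be a full thread.
There exists a constant $K$ such that, for all $N\ge1$ and $E\ge0$, every diagram $D$ of $u^N$ of length $N|u|+E$ contains at least $N-KE$ disjoint copies of $u$ or of its flip, in which each strand plays its own role.
\end{prop}

\begin{proof}
If $E=0$, then $D$ is positive, so $D=u^N$.
Assume that $E\ge1$.
We say that a letter is \emph{bad} if it is negative or if it is a crossing of two poles.
There are $E/2$ negative letters, hence at most $E$ bad ones.
The implicit constants below depend only on $u$.

The group $B_{m+1}/\langle\Delta^2\rangle$ has finite index in the mapping class group of a punctured sphere.
By Lemma \ref{lem2_3} and Behrstock \cite{Behrs1}, $\ell$ is a Morse quasi-geodesic in its Cayley graph.
So, by Dru\c{t}u--Mozes--Sapir \cite[Proposition 3.24]{DrMoSa1}, there exists $R$ such that each path from $\ell(t)$ to $\ell(t')$ of length at most $2(t'-t)$ has a vertex within distance $R$ of the middle third of $\ell([t,t'])$.

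Let $g_i$ be the product of the first $i$ letters of $D$.
We say that $i$ is \emph{near} if $g_i=\ell(t)\Delta^{2a}k$ with $k$ of length at most $R$.
The indices $0$ and $|D|$ are near.
Let $i<i'$ be near indices, with data $(t,a,k)$ and $(t',a',k')$, and with $b$ bad letters between them.
The signed number of crossings of two given poles shows that $a'-a=O(1+b)$.
The exponent sum then gives
\[
i'-i=t'-t+O(1+b)\,.
\]
If $(t'-t)/(1+b)$ is large enough, then the choice of $R$ provides a near index strictly between $i$ and $i'$.
So, successive near indices satisfy $i'-i=O(1+b)$.
After discarding $O(E)$ letters we are thus left with at most $E+1$ subwords without bad letters, in which near indices occur with bounded gaps.

In these subwords, any interval of some bounded length contains near indices $i<i'$ with $k=k'$ and $t\equiv t'\pmod{|u|}$.
No poles cross between them, so $a=a'$, and the positive braid $g_i^{-1}g_{i'}$ equals $g_i^{-1}u^cg_i$ for some $c\ge1$.
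By Lemma \ref{lem2_3}, $g_i\in\cL$.
Let $\ell(t)\Delta^b$ and $\ell(t')\Delta^{b'}$ be the first and the last elements of $\cL$ met along one of the subwords.
Again $b=b'$, so the thread between them is, letter by letter, a subword of a power of $u$ or of its flip.
These threads cover all but $O(E)$ letters of $D$, and there are at most $E+1$ of them.
\end{proof}

We now describe the network along which the computation will run.
It consists of eleven curves drawn in the plane and parametrized by time: a curve $\omega$ and ten \emph{rails}.
The points where two curves cross or touch are the \emph{vertices}.
The curves carry \emph{tolls} at some other points, and some points of $\omega$ are called \emph{pins}.
A \emph{route} is a path which follows the curves forward in time, may change curve at any vertex, and pays the tolls that it passes.

The network is a concatenation of \emph{stages}.
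At the beginning of a stage of \emph{type} $j\in\{0,\dots,9\}$ the rails lie to the right of $\omega$, and we number them from left to right.
The rails $j+1,\dots,10,j,\dots,1$ receive the \emph{ranks} $1,\dots,10$, in this order.
The stage has six successive parts.
\begin{itemize}
\item[(a)]
There is a pin.
Then some pairs of adjacent rails may touch, at vertices called \emph{junctions}, or rail $10$ may have a marked point, called the \emph{detour}.
\item[(b)]
For $i=1,\dots,j$, rail $i$ crosses $\omega$, and then $\omega$ carries a toll $12$.
\item[(c)]
There is a pin, and then the rail of rank $k$ carries a toll $10-k$, for each $k$.
\item[(d)]
For $i=j+1,\dots,10$, rail $i$ touches $\omega$, carries a toll $1$, and then crosses the rails $i+1,\dots,10$.
\item[(e)]
For $i=j,\dots,1$, rail $i$ crosses $\omega$ back, and then carries a toll $1$.
\item[(f)]
The rail of rank $k$ carries a toll $k$, for each $k$, and then there is a pin.
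\end{itemize}
The tolls of each rail add up to $11$.

\begin{lem}\label{lem2_5}
Consider a stage.
\begin{itemize}
\item[(1)]
A route from a pin to the next one which leaves $\omega$ pays more than $\omega$.
\item[(2)]
A route through the stage which starts and ends on rails and which meets $\omega$ pays at least $11$.
If it pays $11$, then it changes curve only at junctions.
\end{itemize}
\end{lem}

\begin{proof}
{\it Proof of Part (1).}
A route which leaves $\omega$ in (b) cannot reach the pin of (c).
After this pin $\omega$ carries no toll, while leaving it costs at least $1$.

{\it Proof of Part (2).}
We may assume that the route pays no toll $12$.
Then it stays on one rail, of rank $k$, during (b) and (c), and it meets $\omega$ in (d) or (e).
We number the vertices of $\omega$ in (d) and (e) by the ranks of their rails, which is also their order in time.
Let $k'\le k''$ be the first and the last of them on the route, and let $k'''$ be the rank of the rail on which the route ends.

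Suppose that the route leaves a rail before this rail has reached $\omega$.
Then it passes to a rail which has already touched $\omega$, and from there it can only pass to a rail of larger rank than the one it left.
So $k\le k'$, with equality only if it does not change rail before the vertex $k'$.
After the vertex $k''$ the route follows the rail of rank $k''$ and pays $1$.
If it then passes to a rail which has not yet touched $\omega$, it must leave it by a rail which crosses it later, and such a rail has larger rank than the previous one.
So $k''\le k'''$, with equality only if it does not change rail after the vertex $k''$.
The route pays at least $(10-k)+1+k'''$, and the result follows.
\end{proof}

If we make the crossings of the rails positive, then a stage of type $j$ gives the half twist $T_j\in B_{10}$ of the strands $j+1,\dots,10$.
Modulo $\Delta^2$ these braids generate $B_{10}$ as a monoid.
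Indeed, let $\delta=\sigma_1\cdots\sigma_9$.
We have $T_0T_1=\Delta^2\delta^{-1}$, $\delta^{10}=\Delta^2$ and $T_8=\sigma_9$, and each $\sigma_i$ is conjugate to $\sigma_9$ by a power of $\delta$.
So we obtain all positive braids, and hence all braids.

We fix a finitely presented group $G=F/\langle\!\langle\mathcal R\rangle\!\rangle$, where $F$ is free.
Let $(g_1,g_1'),\dots,(g_p,g_p')$ be the list of the pairs $(x,x)^{\pm1}$, for $x$ in the basis of $F$, and $(r,1)^{\pm1}$, for $r\in\mathcal R$.
For $N\ge1$ we set
\[
\mathcal M_N=\Big\{\prod_{t=1}^N\prod_{i=1}^p(g_i,g_i')^{\xi_{t,i}}\ \Big|\ \xi_{t,i}\in\{0,1\}\Big\}\subset F\times F\,.
\]
By Mihailova \cite{Mihai1}, a word $z\in F$ is trivial in $G$ if and only if $(z,1)\in\mathcal M_N$ for some $N$, and then this holds for all larger $N$.

The pure braids of $B_3$ which become trivial when the third strand is erased form a free group of rank $2$.
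We embed $F$ in its commutator subgroup.
Then $F\times F\subset B_3\times B_3\subset B_6$, and its elements have exponent sum $0$.
Let $\gamma_i\in B_{10}$ be the product of the following four pure braids: $g_i$ on the strands $1,2,4$, passing behind strand $3$; $g_i'$ on the strands $5,6,7$; a positive full twist of the strands $3,7$; and a positive full twist of the strands $4,8$.
The last two are standard generators of the pure braid group.
Let $X=\{1,2,x,5,6,x'\}$.
Then
\begin{equation}\label{eq2_1}
\pi_X(\gamma_i)=
\begin{cases}
1&\text{if }x=3\text{ and }x'\in\{8,9,10\}\,,\\
(g_i,g_i')&\text{if }x=4\text{ and }x'=7\,,\\
(g_i,1)&\text{if }x=4\text{ and }x'\in\{9,10\}\,,
\end{cases}
\end{equation}
and $\pi_X(\gamma_i)$ has exponent sum $2$ if $(x,x')$ is $(3,7)$ or $(4,8)$.
We choose $e_i$ and an expression of $\gamma_i\Delta^{2e_i}$ as a product of braids $T_j$, and we set $e=e_1+\dots+e_p$.

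A \emph{period} of the network consists of the following stages.
\begin{itemize}
\item
A stage of type $8$ with the junction $(8,9)$, and then a stage of type $9$ with the detour.
\item
For $i=1,\dots,p$, the stages given by the expression of $\gamma_i\Delta^{2e_i}$, the first of which has the junctions $(3,4)$, $(7,8)$, $(9,10)$.
\item
A stage of type $9$ with the junctions $(3,4)$, $(7,8)$, $(9,10)$, and then $(8,9)$.
\end{itemize}
We denote by $q$ the number of these stages.
A \emph{schedule} $\cS$ consists of routes through $N$ periods for six \emph{runners}, which start and end on the rails $1,2,3,5,6,8$ and change curve only at junctions.
It is \emph{honest} if no runner takes a detour.
The runners form a positive pure braid $\tau(\cS)\in B_6$.
The schedule $\cS_0$ in which no runner changes curve is honest, and $\tau(\cS_0)=\Delta^{2eN}$ has length $30eN$.

\begin{lem}\label{lem2_6}
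Let $z\in F$ and $N\ge|z|+2$.
\begin{itemize}
\item[(1)]
If $\cS$ is honest, then $\tau(\cS)$ has length at least $30eN$.
The braids of this length given by honest schedules are exactly the elements of $\Delta^{2eN}\mathcal M_N$.
\item[(2)]
There is an explicit schedule $\cS_1$ with exactly one passage through a detour such that $\tau(\cS_1)=\Delta^{2eN}(z,1)$.
\end{itemize}
\end{lem}

\begin{proof}
The first stage of a period carries rail $9$ to position $10$, where the detour lies.
So, in an honest schedule, the sixth runner begins each $\gamma_i$ on rail $7$ or $8$.
The third runner begins it on rail $3$ or $4$, and all these choices are free.
Part (1) follows from \eqref{eq2_1} and the sentence after it.

In $\cS_1$ the sixth runner passes to rail $9$ at the first junction, takes the detour, and stays on the last two rails.
It ends each period on rail $10$, and thus avoids the next detour, except that in the last period it returns to rail $8$.
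In the $t$-th period, for $t\le|z|$, the third runner uses rail $4$ for the pair $(x,x)$, where $x$ is the $t$-th letter of $z$.
Otherwise it uses rail $3$.
We conclude with \eqref{eq2_1}.
\end{proof}

Our next task is to turn schedules into braid diagrams.
The constants are chosen in the order in which they appear, and none of them depends on $z$ or $N$.

Set $d=30q+300$.
We redraw a period with discrete time and integer positions.
A step from time $t$ to time $t+1$ is \emph{common} if every curve moves by $\pm1$.
A unit of toll becomes two steps in which its curve moves by $1$ and returns, while the other curves rest.
A pin becomes a step in which nothing moves.
All other steps are common.
We require the following.
\begin{itemize}
\item
Outside the tolls, all positions at a given time have the same parity.
The curve $\omega$ has positions $\le0$, and it is at $0$ at the pins.
At the first and last pins of the stages the rails occupy a fixed set of positions $\ge d$.
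\item
Any two curves are at distance at least $d$, except during one time interval for each vertex, its \emph{encounter}, in which the two curves of the vertex reach a common position and cross or touch there.
Encounters are separated from each other, and from tolls and pins, by common steps.
In an encounter which involves $\omega$ both curves have negative positions.
\item
The largest position $h$ is reached only once in a period, at the detour.
\end{itemize}
This is achieved by spacing the curves widely and moving them one at a time while the others oscillate in place.
Let $C$ be the number of common steps in a period.
Each runner travels the distance $\kappa_r=C+22q$ per period.

Choose $L$ so that $1-L$ lies more than $\kappa_r+2$ to the left of all positions used so far, and set $n_1=5\kappa_r^2$.
In a \emph{far phase} the rails rest, and $\omega$ stands at $-L$ and pays $n_1$ units of toll by moving to $1-L$ and back, with a pin before and after each unit.
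We add to the beginning of each stage a far phase followed by a \emph{jump} of $\omega$ from $-L$ to $0$, in one step in which the rails rest.
We add to its end a jump back to $-L$ followed by a far phase.
Let $\kappa_a$ be the distance travelled by $\omega$ in a period, so that $\kappa_a\ge\kappa_r$.
Let $S_t$ be the set of the positions of the curves at time $t$.

We take poles $P_i$ for $-L-\kappa_a-3\le i\le h+\kappa_a+4$, in this order.
The space between $P_i$ and $P_{i+1}$ is the \emph{gap} $i$, and there are also two unbounded gaps.
A \emph{trip} is a thread in which the needle goes from the far left to the far right and back, possibly with some words inserted on its way to the right.
\begin{itemize}
\item
The \emph{round} $t$ consists of $\kappa_a+1$ trips.
In each of them we insert $(P_{i+1}^2P_i^2)^w$ at every bounded gap $i\notin S_t$.
\item
The trip of a pin has one insertion, at the gap of the pin, namely
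\begin{equation}\label{eq2_2}
P^{2n_2}Q^2P^{2n_2}Q^2P^{2n_2}Q^2P^{2n_2}\,.
\end{equation}
Here $(P,Q)=(P_1,P_0)$ at the gap $0$, and $(P,Q)=(P_{-L},P_{1-L})$ at the gap $-L$.
We call $P$ the \emph{axle} of the pin.
\end{itemize}
Let $u$ be the product of the rounds for all the times of a period, with the trip of each pin placed between the two rounds that it separates.
We choose $w$ larger than $16$ times the number of trips in $u$.
Let $\rho_0$ be the number of letters of $u$ outside the powers $P^{2n_2}$.
We choose $n_2$ so that $4n_2-\rho_0\ge10\kappa_a^2$.
By parity each bounded gap lies outside some $S_t$, so $u$ is full.

Let $\cS$ be a schedule.
We define a diagram $D(\cS)$ by adding to $u^N$ seven strands: an \emph{anchor} $a$, which follows $\omega$, and the six runners.
During each round these strands stand in the gaps given by their positions, and between rounds they go straight to their next gaps.
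The needle crosses a strand standing in the gap $i$ only when it goes from $P_i$ to $P_{i+1}$ or back.
Two of the seven strands cross once where their curves cross, a runner crosses the anchor twice where its rail touches $\omega$, and they do not cross otherwise.
All these crossings among the seven strands are positive.
The runners pass behind the poles and the needle.
So does the anchor, with two exceptions: its crossings with $P_{1-L}$ are positive, and so are its six crossings with the needle caused by the three factors $Q^2$ of each word \eqref{eq2_2}.

The diagram $D(\cS)$ is a pure braid, and its number of strands depends only on the presentation of $G$.
We set $D_0=D(\cS_0)$.

\begin{lem}\label{lem2_7}
The braid represented by $D(\cS)$ depends only on $N$ and $\tau(\cS)$.
If all runners but one are erased, then it depends only on $N$.
\end{lem}

\begin{proof}
Suppose that the strands of a set $X$ pass behind all the others in some diagram.
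If at both ends we slide them behind the others to the far right, then the braid becomes the juxtaposition of its retractions to the complement of $X$ and to $X$.
We slide the runners in this way at both ends of $D(\cS)$, before each part (d), and after each part (e).
Outside the parts (d) and (e) we obtain braids which do not involve the runners and do not depend on $\cS$.

In (d) and (e) the anchor also passes behind the poles and the needle, and we slide it next to the runners.
Up to factors which do not involve the runners and do not depend on $\cS$, we are left with a braid of $B_7$ whose first strand is the anchor.
Suppose that $j$ runners have crossed the anchor in (b), and let $k=6-j$.
This braid is $\sigma_1\cdots\sigma_j\,\Theta\,\sigma_j\cdots\sigma_1$, where $\Theta$ is obtained by adding $j$ to the indices in
\[
\Theta_k=(\sigma_1\delta_k)(\sigma_1\delta_{k-1})\cdots(\sigma_1\delta_1)\,,\quad\delta_l=\sigma_1\cdots\sigma_l\,.
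\]
Let $\Omega_k=\sigma_1\cdots\sigma_k\sigma_k\cdots\sigma_1$.
From $\delta_k\sigma_i=\sigma_{i+1}\delta_k$ for $i<k$ we get $\sigma_1\delta_k\Omega_{k-1}=\Omega_k\,\sigma_2\cdots\sigma_k$.
By induction, $\Theta_k$ is the product of $\Omega_k$ and the half twist of the strands $2,\dots,k+1$.
So our braid is the product of $\Omega_6$ and the half twist of the last $k$ runners, and the latter is the contribution of the stage to $\tau(\cS)$.
The braids of the runners commute with $\Omega_6$ and with all the other factors.
Hence, up to a fixed conjugation, $D(\cS)$ is the product of $\tau(\cS)$ and a braid independent of $\cS$.
\end{proof}

We now study an arbitrary diagram $D$ on the same strands.
Let $H$ be the set formed by the poles and the needle.
A \emph{block} is a subword of $D$ whose image under $\pi_H$ is a copy of $u$ or of its flip, as in Proposition \ref{prop2_4}.
In both cases the gaps are named after their poles, so the two cases are treated alike.

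Let $x$ be the anchor or a runner, and let $\kappa$ be $\kappa_a$ or $\kappa_r$ accordingly.
The \emph{cost} of $x$ in a subword is its number of crossings with the poles plus $1/w$ times its number of crossings with the needle.
In a period of $D_0$ this cost lies between $\kappa$ and $\kappa+\frac12$, by the choice of $w$.
The \emph{excess} of $x$ in a block is its cost in the block minus its cost in a period of $D_0$.

Suppose that, in a block, $x$ visits a gap $x_t\in S_t$ during round $t$, for each $t$ in some interval.
We choose a curve with position $x_t$ at time $t$.
A change of curve from $t$ to $t+1$ is a \emph{hop} unless these two curves are in an encounter at time $t$.
At a hop we have $|x_{t+1}-x_t|\ge d-1$, and at a common step we have $|x_{t+1}-x_t|\ge1$ by parity.
If there is no hop, then the curves chosen outside the encounters form a route, and each unit of toll on it adds $2$ to $\sum|x_{t+1}-x_t|$.

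We say that $x$ is \emph{regular} in a block if it has such a sequence $(x_t)$ for the whole period, without hop, if its number of crossings with the poles equals $\sum|x_{t+1}-x_t|=\kappa$, and if its route is the expected one.
This means that the route is $\omega$ if $x$ is the anchor, and that it follows the rails and changes curve only at junctions if $x$ is a runner.
A regular strand crosses the needle at least twice in each trip.
A regular anchor stays in the gap of a pin during its trip, so it crosses the needle six more times there.
Hence a regular strand has nonnegative excess.
Moreover, a regular anchor crosses no axle and crosses $P_{1-L}$ as often as in a period of $D_0$, and a regular runner does not cross $P_{1-L}$.

\begin{lem}\label{lem2_8}
Consider a block.
\begin{itemize}
\item[(1)]
Suppose that the anchor has excess less than $\frac12$.
Then either it is regular, or during some word \eqref{eq2_2} it crosses neither the needle nor the axle.
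\item[(2)]
Suppose that the anchor is regular and that a runner $y$ has excess less than $\frac12$.
Then either $y$ is regular, or the block has a subword in which the anchor crosses $P_{1-L}$ at least $6n_1+2$ times and $y$ crosses neither of these two strands.
\end{itemize}
\end{lem}

\begin{proof}
A strand with excess less than $\frac12$ has cost less than $\kappa+1$, so it has at most $\kappa$ crossings with the poles.
In each round $t$ it visits $S_t$ or an unbounded gap.
Otherwise, in each of the $\kappa_a+1$ trips, it would either cross a pole, or stay in a bounded gap outside $S_t$ and cross the needle at least $w$ times.

{\it Proof of Part (1).}
Assume that the second alternative fails.
Then at each pin the anchor comes within distance $1$ of the gap of the pin.
So it cannot reach an unbounded gap, and it has a sequence $(x_t)$.
Consider its path between these visits for two successive pins.
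Suppose that the first or the last $x_t$ of this path is not on $\omega$, or that there is a hop.
Then its number of crossings with the poles exceeds by at least $d-5$ the number of common steps between the pins, or the number $L$ in the case of a jump.
This is more than the distance travelled by $\omega$, which pays at most $108$ units of toll between two pins.
In the remaining case Lemma \ref{lem2_5}\,(1) shows that the anchor travels at least as far as $\omega$, with equality only if its route is $\omega$.
The distances travelled by $\omega$ add up to $\kappa_a$, so equality holds everywhere and the anchor is regular.

{\it Proof of Part (2).}
If $y$ visits an unbounded gap, then it never comes close to the anchor or to $P_{1-L}$, and we take the whole block.
Otherwise $y$ has a sequence $(x_t)$.
By the choice of $L$ it never enters the gaps $-L$ and $1-L$.
Since $\kappa_r=C+22q<C+d-2$, there is no hop.
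So $y$ has a route, which starts and ends each stage on a rail.
If this route meets $\omega$ in every stage, then $y$ is regular by Lemma \ref{lem2_5}\,(2).

Suppose that it does not meet $\omega$ in some stage.
From the beginning of round $t$ to that of the next round $y$ stays within $22q+2$ of $x_t$.
The anchor stays within $1$ of $\omega$ or of a curve in an encounter with $\omega$, except around the jumps, when its position is $\le0$ and the rails have positions $\ge d$.
So $y$ does not cross the anchor in this stage.
We take this stage together with the adjacent far phase of a neighboring stage of the block.
The anchor crosses $P_{1-L}$ there $(4n_1+2)+2n_1$ times.
\end{proof}

We give weight $1$ to the runners, $U$ to the anchor, $V$ to the needle, and $wV$ to the poles, except that $P_h$ has weight $wV+1$.
The pole $P_h$ is crossed by a runner only at a detour.
Hence, if $\tau(\cS)$ has length $30eN$ and $\cS$ has $k$ passages through a detour, then
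\begin{equation}\label{eq2_3}
|D(\cS)|_\mu=|D_0|_\mu+2k\,.
\end{equation}
The following proposition is the last ingredient of the proof.

\begin{prop}\label{prop2_9}
The integers $U$ and $V$ can be chosen so that the following holds for all $z\in F$ and $N\ge|z|+2$.
If a diagram $D$ equivalent to $D(\cS_1)$ satisfies $|D|_\mu\le|D_0|_\mu$, then $(z,1)\in\mathcal M_N$.
\end{prop}

\begin{proof}
By Lemma \ref{lem2_7}, the retractions of $D$ and $D_0$ to any set containing at most one runner are equivalent.
Let $E=|\pi_H(D)|-N|u|$.
The implicit constants below do not depend on $z$, $N$, $D$, $U$ or $V$.

We treat the anchor and the runners by the same count.
Let $x$ be one of these strands, and let $X_x$ be its cost in $D$ minus its cost in $D_0$.
We use a family of $N-N_x$ disjoint blocks, with $N_x\ge0$.
For the anchor it is given by Proposition \ref{prop2_4}, so $N_a=O(E)$.
For a runner it consists of those of these blocks in which the anchor is regular.
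We set $E_a=E$ and, for a runner $y$,
\[
E_y=c_{aP_{1-L}}(D)-c_{aP_{1-L}}(D_0)\ge0\,.
\]
Let $Y$ be the cost of $x$ outside the family plus the sum of its excesses in the blocks where the excess is at least $\frac12$.
There are at most $2Y$ such blocks, and $x$ has at most $(2\kappa+3)Y$ crossings with the poles in them and outside the family.
Let $s$ be the number of the other blocks in which $x$ is not regular.

Each of these $s$ blocks satisfies the second alternative of Lemma \ref{lem2_8}, and we apply Lemma \ref{lem2_2} to a retraction onto three strands.
If $x$ is a runner, we take $v=a$, $p=P_{1-L}$, $\rho=4n_1+2$ and $\lambda=2n_1$.
If $x$ is the anchor, we take for $v$ the needle, for $p$ an axle, $\rho=4n_2+\rho_0$ and $\lambda=4n_2-\rho_0$, and we add the inequalities for the two axles.
In both cases $\lambda\ge10\kappa^2$, and $x$ does not cross $p$ where it is regular.
So
\[
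10\kappa^2s\le(2\kappa+3)Y+\kappa s+E_x\,,\quad\text{hence}\quad(\kappa+1)s\le\tfrac12Y+E_x\,.
\]
On the other hand $X_x\ge Y-(\kappa+1)(s+N_x)$.
Therefore
\begin{equation}\label{eq2_4}
A_x:=X_x+E_x+(\kappa+1)N_x\ge\tfrac12Y\ge0\,.
\end{equation}
It also follows that the number of blocks of the family in which $x$ is not regular, and the number of crossings of $x$ with the poles outside the blocks where it is regular, are $O(A_x+E_x)$.

Choose a constant $K_1$ such that $A:=X_a+K_1E\ge A_a+E$.
By the above applied to the anchor, $N_y$ and $E_y$ are $O(A)$ for each runner $y$.
So, by \eqref{eq2_4}, there is a constant $K_2$ such that $X_y\ge-K_2A$.
We choose $U>6K_2$ and $V>wUK_1$.

Two strands of $H$ cross at least as often in $D$ as in $D_0$, and so do the anchor and a runner.
Let $R$ be the number of crossings between runners in $D$ minus $30eN$.
We have $R\ge0$, since $\tau(\cS_1)$ has exponent sum $30eN$.
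Let $R'$ be the number of crossings of the runners with $P_h$.
In $D_0$ only the needle crosses $P_h$, so the extra unit of weight of this pole contributes at least $R'$ to $|D|_\mu-|D_0|_\mu$.
Thus
\begin{align*}
0\ge|D|_\mu-|D_0|_\mu&\ge V^2E+wVUX_a+wV\sum_yX_y+R+R'\\
&\ge V(V-wUK_1)E+wV(U-6K_2)A+R+R'\,.
\end{align*}
Hence $E=A=R=R'=0$.
Then $X_a=0$ and $N_y=E_y=0$, so $X_y=A_y\ge0$, and the first line gives $X_y=0$.
We conclude that there are $N$ blocks, that each runner is regular in all of them, and that no runner crosses a pole outside them.
So the routes of the runners form a schedule $\cS$, which is honest since $R'=0$.

Two regular runners can be in the same gap only during an encounter of their rails.
A junction involves only one runner, so this encounter is a crossing of two rails, and the two runners cross an odd number of times in it.
By Lemma \ref{lem2_6}\,(1) there are at least $30eN$ such encounters.
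Since $R=0$, there are exactly $30eN$ of them, each contains one crossing, and all these crossings are positive.
Hence the retraction of $D$ to the runners is $\tau(\cS)$, and $\tau(\cS)\in\Delta^{2eN}\mathcal M_N$.
This retraction also represents $\tau(\cS_1)=\Delta^{2eN}(z,1)$, so $(z,1)\in\mathcal M_N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1_1}]
Let $n_G$ be the sum of the weights.
For $z\in F$ and $N\ge|z|+2$, let $W(z,N)=D(\cS_1)^\mu$.
This is a word of $B_{n_G}$ which can be written in time polynomial in $N$.
We claim that it is not minimal if and only if $(z,1)\in\mathcal M_N$.

Its length is $|D_0|_\mu+2$ by \eqref{eq2_3}.
If $(z,1)\in\mathcal M_N$, then Lemma \ref{lem2_6} gives an honest schedule $\cS$ with $\tau(\cS)=\tau(\cS_1)$.
By Lemma \ref{lem2_7} and \eqref{eq2_3}, $D(\cS)^\mu$ is an equivalent shorter word.
Conversely, equivalent words have lengths of the same parity, so an equivalent shorter word has length at most $|D_0|_\mu$.
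Lemma \ref{lem2_1} and Proposition \ref{prop2_9} then give $(z,1)\in\mathcal M_N$.
This proves the claim.
Retracting to the first $n_G$ strands shows that it also holds in $B_n$ for all $n\ge n_G$.

{\it Proof of Part (1).}
A shorter equivalent word can be checked in polynomial time, so the set of minimal words is in co-NP.
By Sapir--Birget--Rips \cite{SaBiRi1} and Birget--Ol'shanskii--Rips--Sapir \cite{BORS1}, there exists a finitely presented group $G$ with NP-complete word problem and polynomial Dehn function.
If $z$ is trivial in $G$, then a van Kampen diagram expresses $z$ as a product of polynomially many conjugates of relators and their inverses, with conjugators of polynomial length.
So there is a polynomial $f$, with $f(k)\ge k+2$, such that $z$ is trivial in $G$ if and only if $(z,1)\in\mathcal M_{f(|z|)}$.
By the claim, this holds if and only if $W(z,f(|z|))$ is not minimal.

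{\it Proof of Part (2).}
Now let $G$ be a finitely presented group with unsolvable word problem.
The periods of $\cS_1$ other than the first $|z|+1$ and the last one can be taken all equal.
Hence $W(z,|z|+2+k)=\alpha\beta^k\gamma$, where $\alpha,\beta,\gamma$ are computable from $z$.
By the claim, these words are minimal for all $k$ if and only if $z$ is nontrivial in $G$, which is undecidable.
If the set of minimal words were context-free, then the set of $k$ such that $\alpha\beta^k\gamma$ is minimal would be an effectively given context-free language over one letter.
Such a language is effectively regular, so we could decide whether it contains every $k$.

We take for $n_0$ the larger of the two numbers $n_G$.
\end{proof}

\end{document}
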